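\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{slemma}{Sublemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}

\begin{document}
\title[The fundamental group of the moduli space of cubic surfaces]{The fundamental group of the moduli space of cubic surfaces is virtually poly-free and residually finite}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the orbifold fundamental group of the moduli space of smooth complex cubic surfaces is virtually poly-free and residually finite. So is the fundamental group of the space of all smooth cubic surfaces in $\PP^3$. The argument also recovers the asphericity of the moduli space, without using the period map.
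\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal S\subset\PP^{19}$ be the space of smooth cubic surfaces in the complex projective space $\PP^3$. The {\it moduli space} of smooth cubic surfaces is the orbifold $\mathcal M=\mathcal S/PGL_4(\CC)$. We study the two groups
$$\Phi=\pi_1(\mathcal S)\qquad\text{and}\qquad\Gamma=\pi_1^{orb}(\mathcal M).$$
A {\it marking} of a cubic surface is an ordered sextuple of pairwise disjoint lines on it. Marked surfaces form a connected finite covering $\mathcal S'$ of $\mathcal S$, whose deck group is the Weyl group of type $E_6$. See [\cite{Dol}, Chapter 9] for this classical material.

A group is {\it poly-free} if it has a finite subnormal series whose factors are free groups, of arbitrary rank. It is {\it residually finite} if every nontrivial element survives in a finite quotient, and {\it residually $2$} if this quotient can be taken to be a $2$-group. A group has a property {\it virtually} if some subgroup of finite index has it.

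The analogues of $\Phi$ for binary forms and for plane cubics are well understood: they are the braid groups of the sphere, and an extension of $SL_2(\ZZ)$ by a finite group (\cite{DL}). For cubic surfaces, Libgober \cite{Lib} and Looijenga \cite{Loo} found presentations in terms of Artin groups. Allcock, Carlson and Toledo \cite{ACT1} identified $\mathcal M$ with the complement of a totally geodesic divisor in an arithmetic quotient of the complex $4$-ball, and Allcock \cite{All} deduced that $\mathcal M$ is aspherical. By \cite{ACT2}, the map from $\Gamma$ to the arithmetic group has an infinitely generated kernel, and $\Gamma$ is not a lattice in any Lie group with finitely many components.

To our knowledge, it has remained open whether $\Gamma$ is residually finite. This is a real issue for groups of this kind. Toledo's first examples of projective groups which are not residually finite come from complements of totally geodesic divisors in other arithmetic quotients (\cite{Tol}).

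We answer the question with the strategy that Li and Roushon \cite{LR} used for the affine Artin group of type $\wt B_n$. After a change of coordinates and a passage to a covering, the space is described by conditions $w_i\neq\pm w_j$, and the squares $w_i^2$ then define a fibration over a configuration space. Fibrations of this type go back to Brieskorn \cite{Br}; see also \cite{ADR}. In those papers the fibers are curves. Here they are complex surfaces (Proposition \ref{fibration}), and most of our work concerns their fundamental group.

\begin{thm}\label{mt}
Each of the groups $\Gamma$ and $\Phi$ has a subgroup of finite index which is poly-free and residually $2$. In particular, $\Gamma$ and $\Phi$ are residually finite.
\end{thm}

\begin{proof}
Let $Y$ be the space of ordered sextuples $(p_1,\dots,p_6)$ in $\PP^2$, with no three points on a line and not all six on a conic, modulo $PGL_3(\CC)$. Moving $p_1,\dots,p_4$ to $(1:0:0)$, $(0:1:0)$, $(0:0:1)$, $(1:1:1)$ identifies $Y$ with a Zariski open subset of $\PP^2\times\PP^2$.

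Blowing down the six lines shows that a point of $\mathcal S'$ amounts to a point of $Y$ together with a basis, up to a scalar, of the space of cubic forms vanishing at the $p_i$. For $i=1,2$, let $q_i$ be the quadratic form which vanishes at the five points other than $p_i$ and has the value $1$ at the $i$-th standard basis vector. Then $x_2q_1$, $x_3q_1$, $x_1q_2$, $x_3q_2$ is such a basis. Hence $\mathcal S'\cong Y\times PGL_4(\CC)$, and $\pi_1(Y)$ is a subgroup of finite index in both $\Gamma$ and $\Phi$.

The conic through $p_1,\dots,p_5$ is smooth and misses $p_6$. So we can instead choose coordinates in which
$$p_i=(1:w_i:w_i^2)\quad(1\leq i\leq5),\qquad p_6=(0:1:0),$$
with $w_i\in\PP^1$. Projection from $p_6$ acts on the conic as $w\mapsto w^2$. Therefore, $Y$ is the quotient of
$$P=\{w\in(\PP^1)^5\ |\ w_i\neq\pm w_j\ \text{for}\ i\neq j\}$$
by the stabilizer of the conic and $p_6$. This stabilizer consists of the maps $(w_i)\mapsto(\lambda w_i)$ and $(w_i)\mapsto(\lambda/w_i)$, for $\lambda\in\CC^*$.

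We now construct a finite covering of $Y$. Put
$$Z=\{z=(z_1,z_2)\in(\CC-\{0,1\})^2\ |\ z_1\neq z_2\},$$
and attach to $z\in Z$ the pairwise independent linear forms
$$\ell_1=s,\quad\ell_2=t,\quad\ell_3=s-t,\quad\ell_4=s-z_1t,\quad\ell_5=s-z_2t$$
in $(s,t)\in\CC^2$, and the curve
$$C_z=\{u\in\PP^4\ |\ u_i^2=\ell_i(u_1^2,u_2^2)\ \text{for}\ i=3,4,5\}.$$
The group $G=\{\pm1\}^5/\{\pm1\}$ acts on $C_z$ by sign changes, and its orbits are the fibers of $u\mapsto(u_1^2:u_2^2)$. At most one coordinate of $u\in C_z$ vanishes. If $u_i=0$, the stabilizer of $u$ is generated by the $i$-th sign change; all other points have trivial stabilizer. Let
$$X=\{(z,u,v)\ |\ z\in Z,\ u,v\in C_z,\ v\notin Gu\}.$$
This is a connected complex manifold, by Lemma \ref{family}. For a point of $X$, the vectors $a=(u_1^2,u_2^2)$ and $b=(v_1^2,v_2^2)$ form a basis of $\CC^2$, so $u_i$ and $v_i$ never vanish together. It follows that $G\times\ZZ/2$ acts freely on $X$, where $G$ acts diagonally and $\ZZ/2$ exchanges $u$ and $v$.

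Set $w_i=u_i/v_i$. Then $w_i^2$ is the image of $[\ell_i]$ under the projective isomorphism $[\ell]\mapsto\ell(a)/\ell(b)$, and so $w\in P$. Rescaling $u$ or $v$ only rescales $w$. Thus we obtain a holomorphic map $\eta:X\to Y$.

Conversely, let $w\in P$. There are a unique $z\in Z$ and a unique projective isomorphism taking $[\ell_i]$ to $w_i^2$ for all $i$. The latter determines $(a,b)$ up to a common scalar. Once $(a,b)$ is chosen, the equations
$$u_i^2=\ell_i(a),\qquad v_i^2=\ell_i(b),\qquad u_i/v_i=w_i$$
have exactly two solutions $\pm(u_i,v_i)$. Replacing $w$ by $1/w$ exchanges $u$ and $v$. Hence $\eta$ induces a holomorphic bijection $X/(G\times\ZZ/2)\to Y$ of complex manifolds, and so $\eta$ is a covering of degree $32$.

Thus $\pi_1(X)$ has finite index in $\Gamma$ and in $\Phi$. By Proposition \ref{fibration}, it is poly-free and virtually residually $2$. Since poly-freeness passes to subgroups, the theorem follows.
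\end{proof}

\begin{rem}{\rm
Some factors of our series have infinite rank, so the residual finiteness needs a separate argument. Theorem \ref{mt} implies that $\Gamma$ and $\Phi$ are Hopfian and virtually right orderable. We do not know whether they are linear.}
\end{rem}

\section{A fibration}

This section is devoted to the following statement about the space $X$ defined above.

\begin{prop}\label{fibration}
The map $f:X\to Z$, $(z,u,v)\mapsto z$, is a locally trivial fibration. Its fiber is
$$U=\{(u,v)\in C\times C\ |\ v\neq gu\ \text{for all}\ g\in G\},$$
where $C=C_z$ is a compact Riemann surface of genus $5$. The space $U$ is aspherical, and $\pi_1(U)$ is poly-free and residually $2$.

As a result, $\pi_1(X)$ is poly-free and virtually residually $2$.
\end{prop}

\begin{rem}{\rm
The $C_z$ are the classical Humbert curves. Lemma \ref{free} below is a singular version of a known fact: the complement of disjoint totally geodesic submanifolds of codimension two in a Hadamard manifold has a free fundamental group (compare \cite{Tol} and \cite{Gro}). In Lemmas \ref{good} and \ref{residual} we combine Smith theory with three other known ideas. These are Serre's notion of goodness ([\cite{Ser}, I.2.6]), the use of an involution to separate a subgroup (\cite{LN}), and Stallings' control of nilpotent quotients by homology in degrees one and two (\cite{Sta}).}
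\end{rem}

\begin{cor}\label{kpione} {\rm (\cite{All})}
The manifold $Y$, and hence the orbifold $\mathcal M$, is aspherical.
\end{cor}

\begin{proof}
By \cite{FN}, $Z$ fibers over $\CC-\{0,1\}$, and the fiber is a plane with three punctures. So $Z$ is aspherical. By Proposition \ref{fibration} the same holds for $X$, which covers $Y$.
\end{proof}

This proof makes no use of the ball quotient. It does use Allcock's curvature theorem, which we apply to $C\times C$. We state that theorem next, along with a special case of [\cite{McC}, Theorem 6]. For basic facts on CAT(0) spaces see \cite{BH}.

\begin{thm}\label{allcock} {\rm (Allcock \cite{All})}
Let $M$ be a complete connected Riemannian manifold of nonpositive sectional curvature. Remove from $M$ a locally finite family of closed totally geodesic submanifolds of codimension two, whose normal spaces are mutually orthogonal wherever they meet. Then the metric completion of the universal cover of the complement is a CAT(0) space.
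\end{thm}

\begin{thm}\label{mccord} {\rm (McCord)}
Let $V'$ be a subspace of a topological space $V$. Suppose that $V$ has a basis of open sets $O$ for which $O\cap V'\to O$ is a weak homotopy equivalence. Then $V'\to V$ is a weak homotopy equivalence.
\end{thm}

We begin with the family of curves $\mathcal C=\{(z,u)\ |\ z\in Z,\ u\in C_z\}$.

\begin{lemma}\label{family}
$\mathcal C$ is a complex manifold, and $\mathcal C\to Z$ has $G$-equivariant local trivializations. Each $C_z$ is connected and has genus $5$.
\end{lemma}

\begin{proof}
The three equations of $C_z$ are linear in the $u_i^2$. Their $3\times5$ coefficient matrix has kernel $\{(\ell_i(a))_i\ |\ a\in\CC^2\}$, in which no nonzero vector has two vanishing coordinates. So any three of its columns are independent. The Jacobian matrix with respect to $u$ is obtained by multiplying the $i$-th column by $2u_i$. Since at most one $u_i$ vanishes, it has rank $3$.

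Hence $\mathcal C\to Z$ is a proper submersion. Lifting the coordinate vector fields of $Z$, averaging the lifts over $G$ and integrating them gives equivariant local trivializations.

A complete intersection curve is connected. The map $C_z\to C_z/G=\PP^1$ has degree $16$ and $5\cdot8$ simple ramification points. So $\chi(C_z)=32-40=-8$.
\end{proof}

From now on we fix $C=C_z$ with its hyperbolic metric, and give $M=C\times C$ the product metric. For $g\in G$, the graph $D_g=\{(u,gu)\ |\ u\in C\}$ is the fixed set of the isometric involution
$$\sigma_g(u,v)=(gv,gu).$$
So it is totally geodesic. As $G$ is an elementary abelian $2$-group, every $\sigma_g$ preserves every graph. A nontrivial stabilizer of a point of $C$ has order two, and its generator acts by $-1$ on the tangent plane. Therefore, at most two graphs pass through a point of $M$, and two graphs which meet are orthogonal.

We shall remove the graphs one at a time. For $J\subset G$ put $U_J=M-\bigcup_{g\in J}D_g$, so that $U_\emptyset=M$ and $U_G=U$. Given $J$ and $h\in G-J$, we write
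$$A=U_J,\qquad D=D_h\cap A,\qquad B=A-D=U_{J\cup\{h\}},\qquad\sigma=\sigma_h.$$
Then $D$ is connected, and it is the fixed set of the involution $\sigma$ of $A$. Let $\wt A$ be the universal cover of $A$. Let $\wt D\subset\wt A$ be the preimage of $D$, with components $\wt D_i$. Since $D$ has real codimension two, there is an exact sequence
\begin{equation}\label{seq}
1\longrightarrow K\longrightarrow\pi_1(B)\longrightarrow\pi_1(A)\longrightarrow1,\qquad K=\pi_1(\wt A-\wt D).
\end{equation}
A {\it meridian} of $\wt D_i$ is an element of $K$ freely homotopic to the boundary of a small disc normal to $\wt D_i$.

Cohomology has coefficients in $\FF_2$ unless others are shown. The letter $N$ denotes a normal subgroup of $\pi_1(A)$ whose index is a power of $2$. We write $A_N$ for the corresponding covering, and $B_N$, $D_N$ for the preimages of $B$, $D$ in it. Direct limits are taken over all $N$. Since $\pi_1(A)$ is finitely generated, the characteristic subgroups are cofinal among them. We call $A$ {\it $2$-good} if
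$$\varinjlim H^k(A_N)=0\quad\text{for all}\ k>0.$$
For $k=1$ this condition always holds. The same definition applies to $B$, using the subgroups of $\pi_1(B)$.

The step from $A$ to $B$ is contained in the next three lemmas. The fourth one deals with the base $Z$.

\begin{lemma}\label{free}
Every $U_J$ is aspherical. The group $K$ is free, and it has a basis consisting of one meridian for each component $\wt D_i$.
\end{lemma}

\begin{lemma}\label{good}
Suppose that $A$ is $2$-good. Then $\varinjlim H^k(B_N)=0$ for $k\geq2$, and evaluation on meridians gives a surjection $\varinjlim H^1(B_N)\to\varinjlim H^0(D_N)$. Moreover, $B$ is $2$-good.
\end{lemma}

\begin{lemma}\label{residual}
If $A$ is $2$-good and $\pi_1(A)$ is residually $2$, then $\pi_1(B)$ is residually $2$.
\end{lemma}

\begin{lemma}\label{extension}
Let $1\to R\to E\to F\to1$ be an exact sequence of finitely generated groups. If $R$ is virtually residually $2$ and $F$ is free, then $E$ is virtually residually $2$.
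\end{lemma}

The proof of Lemma \ref{free} takes place in the metric completion $\ol A$ of $\wt A$, which is CAT(0) by Theorem \ref{allcock}. The covering map extends to a $1$-Lipschitz map $\rho:\ol A\to M$. Put $\ol D=\rho^{-1}(D_h)$, and write $V^*=V-\ol D$ for $V\subset\ol A$.

\begin{slemma}\label{geometry}
\begin{enumerate}
\item For every open $V\subset\ol A$, the inclusion $V\cap\wt A\to V$ is a weak homotopy equivalence. This holds also for $J=G$.
\item The components of $\ol D$ are the closures $\ol D_i$ of the $\wt D_i$. Each $\ol D_i$ is the fixed set of a lift of $\sigma$, and is convex. There is $\epsilon>0$ such that distinct components are at distance at least $8\epsilon$.
\item A geodesic of $\ol A$ which has two points in $\ol D_i$ lies in $\ol D_i$.
\item Let $V\subset\ol A$ be bounded, open and convex, and suppose that it meets $\ol D_i$ and no other component of $\ol D$. Then a small normal circle around any point of $V\cap\wt D_i$ includes into $V^*$ as a homotopy equivalence.
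\end{enumerate}
\end{slemma}

\begin{proof}
We first describe $\ol A$ near a point $x$. Suppose that $\rho(x)$ lies on exactly $k$ of the $D_g$ with $g\in J$; here $k\leq2$. In normal coordinates on a small ball $O$ around $\rho(x)$, the graphs which meet $O$ are coordinate planes of $\mathbb R^2\times\mathbb R^2$. Thus $O\cap A$ is homotopy equivalent to $(S^1)^k$. Its fundamental group injects into $\pi_1(A)$, as one sees from linking numbers with the lifts of the graphs to the universal cover of $M$. So the ball of the same radius around $x$ meets $\wt A$ in a copy of the universal cover of $O\cap A$, and is obtained from it by completing along the graphs.

(1) Small balls in $\ol A$ are convex, hence contractible. By the description above, their intersections with $\wt A$ are contractible too. So Theorem \ref{mccord} applies.

(2) If $x\in\ol D$, then $k\leq1$. A small ball around $x$ meets $\wt D$ in a disc or in the universal cover of a punctured disc. This set is connected, and it is dense in the part of $\ol D$ inside the ball. This gives the first assertion.

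The lift of $\sigma$ which fixes a point of $\wt D_i$ fixes all of $\wt D_i$, and it extends to an isometry of $\ol A$. Its fixed set is convex, lies in $\ol D$ and contains $\ol D_i$. So it equals $\ol D_i$.

Choose $\epsilon$ so that the $8\epsilon$-neighborhood of $D_h$ in $M$ is a tubular neighborhood which meets the other graphs in a union of normal discs. Its radial deformation onto $D_h$ preserves $A$, and so lifts to $\wt A$. This deforms any path of length less than $8\epsilon$ in $\wt A$ with ends in $\wt D$ into $\wt D$. The distance bound follows.

(3) Suppose not. By convexity, the geodesic contains a nondegenerate segment $[x,q]\subset\ol D_i$ followed by a segment $[q,y]$ which meets $\ol D$ only at $q$. We may take $x$ and $y$ as close to $q$ as we wish. Since $D_h$ is totally geodesic, $q\notin\wt A$. So $\rho(q)\in D_h\cap D_g$ for exactly one $g\in J$.

Near $q$, each point of $D_g$ has just one preimage $q'$. A short Riemannian segment ending at $\rho(q')$ either lies in $D_g$ or meets it only at that end, and so it lifts to $\ol A$ with the same length. Hence
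$$d(x,q')=d(\rho(x),\rho(q'))\qquad\text{and}\qquad d(y,q')=d(\rho(y),\rho(q')).$$
As $q$ lies on $[x,y]$, the function $d(\rho(x),\cdot)+d(\rho(y),\cdot)$ on $D_g$ has a local minimum at $\rho(q)$. The segment $[\rho(x),\rho(q)]$ lies in $D_h$, so it is orthogonal to $D_g$. By the first variation formula, $[\rho(q),\rho(y)]$ is also orthogonal to $D_g$. It is therefore tangent to $D_h$, and $\rho(y)\in D_h$. This is a contradiction.

(4) Let $x\in V\cap\wt D_i$, and let $O\subset V\cap\wt A$ be a small ball around $x$. For $0<t\leq1$, let $c_t$ be the map which shrinks all geodesics issuing from $x$ by the factor $t$. By (3), $c_t$ preserves $V^*$ and $O^*$. For small $t$ it maps $V^*$ into $O^*$. So $O^*\to V^*$ is a homotopy equivalence. Finally, $O^*$ deformation retracts to a normal circle.
\end{proof}

\begin{proof}[Proof of Lemma \ref{free}]
Since $\ol A$ is contractible, Sublemma \ref{geometry}(1) shows that $U_J$ is aspherical. It also shows that $K=\pi_1(\ol A^*)$.

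Fix a base point $o\in\wt A-\wt D$, and let $O_r$ be the open ball of radius $r$ around $o$ in $\ol A$. For small $r$, the set $O_r^*=O_r$ is contractible. A compact subset of $\ol A^*$ lies in some $O_r^*$. So the lemma follows by induction from the next claim.

\smallskip
\noindent{\bf Claim.} Let $O_r^*$ be path connected, and put $s=r+\epsilon$. Then $O_s^*$ is path connected, and $\pi_1(O_s^*)$ is the free product of $\pi_1(O_r^*)$ with a free group. The latter has a basis consisting of one meridian for each $\ol D_i$ which meets $O_s$ but not $O_r$.

\smallskip
\noindent{\it Proof of claim.} Let $I$ be the set of all $i$ such that $\ol D_i$ meets $O_s$. For $j=3,4$, let $T_i^j$ be the open $j\epsilon$-neighborhood of $\ol D_i$. These sets are convex, and they are disjoint for distinct $i$. Put
$$W_j=O_r\cup\bigcup_{i\in I}(T_i^j\cap O_s).$$
Let $i\in I$. By Sublemma \ref{geometry}(4), $(T_i^j\cap O_s)^*$ is homotopy equivalent to a normal circle. It meets $O_r^*$ in $(T_i^j\cap O_r)^*$. The convex set $T_i^j\cap O_r$ is not empty, because $s-r=\epsilon$. There are two cases.

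{\bf Case 1.} $\ol D_i$ meets $O_r$. Then $(T_i^j\cap O_r)^*\to(T_i^j\cap O_s)^*$ is a homotopy equivalence, again by Sublemma \ref{geometry}(4).

{\bf Case 2.} $\ol D_i$ misses $O_r$. Then $(T_i^j\cap O_r)^*=T_i^j\cap O_r$ is contractible.

By van Kampen's theorem, the conclusion of the claim holds with $W_j^*$ in place of $O_s^*$, and $\pi_1(W_3^*)\to\pi_1(W_4^*)$ is an isomorphism. It remains to compare $W_3^*$ with $O_s^*$.

For $y\in O_s^*$ put
$$\lambda(y)=\min\Bigl\{\epsilon,\ d(y,o),\ \tfrac12\,d\bigl(y,\textstyle\bigcup_{i\in I}\ol D_i\bigr)\Bigr\}.$$
For $0\leq t\leq1$, let $\theta_t(y)$ be the point at distance $t\lambda(y)$ from $y$ on the geodesic $[y,o]$. This is a homotopy of $O_s^*$ in itself, which starts at the identity and fixes $o$.

If $\lambda(y)$ equals $\epsilon$ or $d(y,o)$, then $\theta_1(y)\in O_r$. Otherwise $y$ is at distance less than $2\epsilon$ from some $\ol D_i$ with $i\in I$, and then $\theta_1(y)\in T_i^3$. Thus $\theta_1(O_s^*)\subset W_3^*$. Hence $O_s^*$ is path connected and $\pi_1(W_3^*)\to\pi_1(O_s^*)$ is surjective.

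Also, $\theta_t(W_3^*)\subset W_4^*$ for all $t$. Suppose that a loop $\alpha$ in $W_3^*$ is null-homotopic in $O_s^*$. Then $\theta_1\alpha$ is null-homotopic in $W_3^*$. So $\alpha$ is null-homotopic in $W_4^*$, and hence in $W_3^*$. This proves injectivity, and with it the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{good}]
We first show that
\begin{equation}\label{smith}
\varinjlim H^j(D_N)=0\quad\text{for}\ j>0.
\end{equation}
Put the base point of $A$ on $D$, and consider only characteristic subgroups $N$. Then $\sigma$ lifts to an involution of each $A_N$ fixing the base point, compatibly with the covering maps. Its fixed set $E_N$ is a union of components of $D_N$.

The involution acts freely off $E_N$, and $A_N$ has real dimension $4$. So the Borel equivariant cohomology $H^k_{\ZZ/2}(A_N,E_N)$ vanishes for $k>4$ ([\cite{Bre}, Chapter VII]). This gives isomorphisms
$$H^5_{\ZZ/2}(A_N)\cong H^5_{\ZZ/2}(E_N)\cong H^0(E_N)\oplus H^1(E_N)\oplus H^2(E_N),$$
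natural in $N$. Take the direct limit of the spectral sequences
$$H^i(\ZZ/2;H^j(A_N))\Longrightarrow H^{i+j}_{\ZZ/2}(A_N).$$
Since $A$ is $2$-good, we get $\varinjlim H^5_{\ZZ/2}(A_N)=H^5(\ZZ/2;\FF_2)=\FF_2$. But $\varinjlim H^0(E_N)\neq0$. So $\varinjlim H^j(E_N)=0$ for $j>0$.

Let $E_N^0$ be the component of $E_N$ through the base point. Restriction to $E_N^0$ is surjective in cohomology, so $\varinjlim H^j(E_N^0)=0$ for $j>0$. These cohomology groups are finite. Hence, given $N$, there is $N'\subset N$ for which $E^0_{N'}\to E^0_N$ induces zero in positive degrees. As $D$ is connected, every component of $D_{N'}$ is a translate of $E^0_{N'}$ by a deck transformation. So $D_{N'}\to D_N$ also induces zero in positive degrees. This proves \eqref{smith}.

Now take the direct limit of the Gysin sequences
$$H^k(A_N)\longrightarrow H^k(B_N)\longrightarrow H^{k-1}(D_N)\longrightarrow H^{k+1}(A_N).$$
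For $k=1$ the middle arrow is evaluation on meridians. The first two assertions of the lemma follow from \eqref{smith} and the $2$-goodness of $A$.

Finally, let $B'\to B$ be a connected regular covering whose deck group $Q$ is a finite $2$-group, and let $k\geq2$. The $Q$-module $\FF_2[Q]$ has a finite filtration with all quotients equal to the trivial module $\FF_2$. By induction along this filtration,
$$\varinjlim H^k(B'\times_BB_N)=\varinjlim H^k(B_N;\FF_2[Q])=0.$$
So every class in $H^k(B')$ vanishes on some $B'\times_BB_N$. A component of this space is a regular covering of $B$ whose degree is a power of $2$. Hence $B$ is $2$-good.
\end{proof}

\begin{proof}[Proof of Lemma \ref{residual}]
We start by showing that two distinct components of $\wt D$ lie over distinct components of $D_N$ once $N$ is small enough.

Put the base point of $A$ on $D$. Let $\wt D_0$ be the component through the base point of $\wt A$, and let $\Delta\subset\pi_1(A)$ be its stabilizer, which is the image of $\pi_1(D)$. The automorphism $\sigma_*$ of $\pi_1(A)$ fixes $\Delta$ pointwise. Conversely, an element fixed by $\sigma_*$ commutes with the lift of $\sigma$ whose fixed set is $\wt D_0$ (Sublemma \ref{geometry}(2)), and so it lies in $\Delta$.

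Thus $\gamma^{-1}\sigma_*(\gamma)\neq1$ for $\gamma\notin\Delta$. Since $\pi_1(A)$ is residually $2$, some characteristic $N$ does not contain this element, and then $\gamma\notin\Delta N$. The components of $\wt D$ and of $D_N$ are indexed by $\pi_1(A)/\Delta$ and $\pi_1(A)/\Delta N$, respectively. So our assertion follows.

Let $m_1,\dots,m_r$ be distinct elements of the basis of $K$ given by Lemma \ref{free}. Note that $K\subset\pi_1(B_N)$ for every $N$.

\smallskip
\noindent{\bf Claim.} Let $Q$ be a finite $2$-group and $q_1,\dots,q_r\in Q$. For all small enough $N$, there is a homomorphism $\psi:\pi_1(B_N)\to Q$ with $\psi(m_i)=q_i$ for all $i$.

\smallskip
\noindent{\it Proof of claim.} A homomorphism that works for one $N$ restricts to one for every smaller $N$. Suppose first that $Q=\ZZ/2$. For small $N$, the $m_i$ are meridians of distinct components of $D_N$. Choose a class in $H^0(D_N)$ with the values $q_i$ on these components. By Lemma \ref{good}, after shrinking $N$ it comes from a class in $H^1(B_N)$, which is the required $\psi$.

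In general we use induction on the order of $Q$. Let $Q_0\subset Q$ be a central subgroup of order $2$, and let $\ol\psi:\pi_1(B_N)\to Q/Q_0$ solve the problem for $Q/Q_0$. Since $B_N$ is aspherical, the obstruction to lifting $\ol\psi$ to $Q$ is a class in $H^2(B_N)$. By Lemma \ref{good} it vanishes after shrinking $N$, and we get a lift $\psi'$. By the first case, after shrinking $N$ once more, there is a homomorphism $\chi:\pi_1(B_N)\to Q_0$ with $\chi(m_i)=\psi'(m_i)^{-1}q_i$. Then $\psi=\psi'\chi$ proves the claim.

\smallskip
Now let $1\neq\gamma\in\pi_1(B)$. If $\gamma\notin K$, then $\gamma$ survives in a finite $2$-quotient of $\pi_1(A)$. Otherwise $\gamma$ is a nontrivial reduced word in some basis elements $m_1,\dots,m_r$. Free groups are residually $2$, so this word has a nontrivial value at some elements $q_1,\dots,q_r$ of a finite $2$-group $Q$. The claim gives $\psi$ with $\psi(\gamma)\neq1$.

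The subgroup $\pi_1(B_N)$ is normal in $\pi_1(B)$, and its index is a power of $2$. So the intersection of the finitely many conjugates of $\ker\psi$ is a normal subgroup of $\pi_1(B)$ whose index is a power of $2$. It does not contain $\gamma$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{extension}]
This is standard. Since $F$ is free, $E=R\rtimes F$. Choose a characteristic subgroup $R_0\subset R$ of finite index which is residually $2$. Let $F_0\subset F$ be the kernel of the action on $H_1(R_0;\FF_2)$. Then $R_0\rtimes F_0$ has finite index in $E$.

Let $R_1\subset R_0$ be a characteristic subgroup whose index is a power of $2$. The automorphisms of a finite $2$-group which are trivial on its Frattini quotient form a $2$-group. So the image $Q$ of $F_0$ in $\operatorname{Aut}(R_0/R_1)$ is a $2$-group, and $(R_0/R_1)\rtimes Q$ is a finite $2$-quotient of $R_0\rtimes F_0$. These quotients detect all nontrivial elements of $R_0$. The remaining nontrivial elements survive in the free group $F_0$, which is residually $2$.
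\end{proof}

It remains to assemble the lemmas.

\begin{proof}[Proof of Proposition \ref{fibration}]
An equivariant local trivialization of $\mathcal C\to Z$ trivializes $\mathcal C\times_Z\mathcal C$ together with the graphs of all elements of $G$. So, by Lemma \ref{family}, $f$ is a locally trivial fibration with fiber $U$. By Lemma \ref{free}, $U$ is aspherical.

We show by induction on $|J|$ that $U_J$ is $2$-good and that $\pi_1(U_J)$ is poly-free and residually $2$.

The kernel of a surjection $\pi_1(C)\to\ZZ$ is the fundamental group of an open surface, so $\pi_1(C)$ is poly-free. It is residually free (\cite{Bau}), hence residually $2$. The top class of a closed surface vanishes mod $2$ in every connected covering of even degree, so $C$ is $2$-good. All three properties pass to $U_\emptyset=C\times C$. For the last one, use the K\"unneth formula and the fact that product coverings are cofinal.

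The inductive step is given by the sequence \eqref{seq} and Lemmas \ref{free}, \ref{good} and \ref{residual}. Taking $J=G$, we find that $\pi_1(U)$ is poly-free and residually $2$. It is finitely generated, because $U$ is a quasi-projective variety.

The Fadell-Neuwirth fibration $Z\to\CC-\{0,1\}$ shows that $Z$ is aspherical, and that $\pi_1(Z)$ has a free normal subgroup of rank $3$ with a free quotient of rank $2$. Hence there is an exact sequence
$$1\longrightarrow\pi_1(U)\longrightarrow\pi_1(X)\longrightarrow\pi_1(Z)\longrightarrow1,$$
and $\pi_1(X)$ is obtained from $\pi_1(U)$ by two successive extensions with finitely generated free quotients. So $\pi_1(X)$ is poly-free, and two applications of Lemma \ref{extension} show that it is virtually residually $2$.
\end{proof}

\end{document}
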